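\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{trm}{Theorem}
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\title{Extremals for fractional and higher order\\ Adams-Moser-Trudinger inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sharp Adams-Moser-Trudinger inequality in $\tilde H^{\frac np,p}(\Omega)$, normed by $\|(-\Delta)^{\frac n{2p}}u\|_{L^p(\R^n)}$, has an extremal function for every $n\ge1$, every $p\in(1,\infty)$ and every open set $\Omega\subset\R^n$ of finite measure. The same holds for Adams' inequality in $W_0^{m,\frac nm}(\Omega)$ for all $m<n$. Under a mild condition on $\partial\Omega$ we also treat Martinazzi's inequality, in which the norm is taken over $\Omega$ only. The proof does not compute the concentration level: we glue the two limit profiles of a concentrating sequence at a finite scale and show that the functional increases.

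We also show that, on an arbitrary open set, the sharp inequality is equivalent to the Poincar\'e inequality.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a nonempty open set of finite measure. Moser \cite{mos} for $m=1$, and Adams \cite{ada} for all integers $0<m<n$, found the largest constant $\alpha(m,n)$ such that
\begin{equation}\label{adams}
\sup_{u\in W_0^{m,\frac nm}(\Omega),\ \|\nabla^mu\|_{L^{n/m}(\Omega)}\le1}\int_\Omega e^{\alpha(m,n)|u|^{\frac n{n-m}}}dx\le C|\Omega|.
\end{equation}
Here $\nabla^m=\Delta^{\frac m2}$ for even $m$ and $\nabla^m=\nabla\Delta^{\frac{m-1}2}$ for odd $m$. Martinazzi \cite{mar} extended this to fractional orders. For $p\in(1,\infty)$ write
$$s:=\frac np,\qquad q:=\frac p{p-1},\qquad
\alpha_{n,p}:=\frac n{|S^{n-1}|}\left(\frac{2^s\pi^{n/2}\Gamma(s/2)}{\Gamma((n-s)/2)}\right)^{q},$$
and let $\tilde H^{s,p}(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in the Bessel potential space $H^{s,p}(\R^n)$. He proved that for $W=\Omega$, and hence for $W=\R^n$,
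\begin{equation}\label{frac}
\sup_{u\in\tilde H^{s,p}(\Omega),\ \|(-\Delta)^{s/2}u\|_{L^p(W)}\le1}\int_\Omega e^{\alpha_{n,p}|u|^q}dx\le c_{n,p}|\Omega|,
\end{equation}
and that $\alpha_{n,p}$ is optimal for both choices of $W$. Our main result is that these inequalities have extremals.

\begin{trm}\label{T1}
Let $\Omega\subset\R^n$ be any nonempty open set of finite measure. For every $p\in(1,\infty)$ the supremum in \eqref{frac} with $W=\R^n$ is attained. For every integer $0<m<n$ the supremum in \eqref{adams} is attained. In both cases every maximizing sequence has a strongly convergent subsequence.
\end{trm}

For $W=\Omega$ we assume that the complement of $\Omega$ is not too thin:
\begin{equation}\label{thick}
\int_{B(x,1)\setminus\Omega}\frac{dy}{|x-y|^n}=\infty\quad\text{for every }x\in\partial\Omega.
\end{equation}
This holds, for instance, if $\Omega$ is Lipschitz.

\begin{trm}\label{T2}
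Let $\Omega$ and $p$ be as in Theorem \ref{T1} and assume \eqref{thick}. Then the supremum in \eqref{frac} with $W=\Omega$ is attained in the completion of $\tilde H^{s,p}(\Omega)$ under the norm $\|(-\Delta)^{s/2}u\|_{L^p(\Omega)}$. Every maximizing sequence has a subsequence converging in this norm.
\end{trm}

This completion is a subspace of $L^2(\Omega)$. It equals $\tilde H^{s,p}(\Omega)$ whenever the two choices of $W$ give equivalent norms.

We recall what was known. For $m=1$, extremals for \eqref{adams} were found by Carleson and Chang \cite{CC} on balls, and by Flucher \cite{flu} and Lin \cite{lin} on bounded domains. For $m>1$ the results we know of are confined to the Hilbert case $n=2m$ on smooth bounded domains. They are due to Lu and Yang \cite{LY} for $m=2$ and to DelaTorre and Mancini \cite{DM} for all $m$. For general $m$ and $n$, de Oliveira and Macedo \cite{OM} bounded the concentration level, and they obtained extremals under Navier conditions for $m=2$ on balls of large dimension. In the fractional setting, Mancini and Martinazzi \cite{MM2} treated the case $n=1$, $p=2$ on intervals.

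The usual strategy is to compute the largest value that a concentrating sequence can produce and to exceed it with an explicit function. We compare the two values without computing either. Suppose that $u_i$ concentrates on balls of measure $e^{-L_i}$. Then $L_i^{1/p}u_i$ has an outer limit $G$ and an inner limit $w$. We glue $G$ to a regularized version of $w$ at a finite scale $L$, losing at most $o(1/L)$. On the other hand the strict convexity of $t\mapsto|t|^q$, which is invisible in the limit, gives a gain of order $1/L$. Hence $u_i$ is not maximizing. On a rough set the concentration point may lie on $\partial\Omega$, so the gluing is done by multiplying $G$ by a suitable function, which preserves the boundary conditions.

On the disk, a favourable term of this order appears in the expansions of \cite{MM1,IMNS}. Our use of Jensen's inequality is the Gibbs variational principle, familiar from the duality between the Onofri and the logarithmic Hardy-Littlewood-Sobolev inequalities \cite{CL}. Li and Sun \cite{LS} recently applied it to Moser's one-dimensional problem.

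Of the three questions raised in \cite[Section 4]{mar}, two were answered by Hyder \cite{hyd} and by Le and Wei \cite{LW}. The remaining one concerns sets of infinite measure. For $m=1$, Battaglia and Mancini \cite{BM} showed that the sharp inequality is equivalent to the Poincar\'e inequality. For higher orders, Fontana and Morpurgo \cite{FM} gave sufficient geometric conditions and left open whether the Poincar\'e inequality suffices. We show that it does.

\begin{trm}\label{T3}
Let $\Omega\subset\R^n$ be any nonempty open set and $p\in(1,\infty)$. Set
$$\lambda_1:=\inf\big\{\|(-\Delta)^{\frac s2}u\|^p_{L^p(\R^n)}:u\in C_c^\infty(\Omega),\ \|u\|_{L^p}=1\big\}.$$
Then, with $C=C(n,p)$ and $1/0=\infty$,
$$\frac1{C\lambda_1}\le\sup_{u\in\tilde H^{s,p}(\Omega),\ \|(-\Delta)^{s/2}u\|_{L^p(\R^n)}\le1}\int_\Omega\min\{1,|u|^p\}\,e^{\alpha_{n,p}|u|^q}dx\le\frac C{\lambda_1}.$$
If $s=m$ is an integer, the same holds with $\nabla^m$ and $\alpha(m,n)$ in place of $(-\Delta)^{s/2}$ and $\alpha_{n,p}$.
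\end{trm}

Section \ref{sec:conc} describes concentrating sequences. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{sec:test}, and Theorem \ref{T3} in Section \ref{sec:inf}. Section \ref{sec:open} lists some open questions, and the Appendix collects standard tools.

\section{Concentrating sequences}\label{sec:conc}

We treat two cases at once.
\begin{itemize}
\item The \emph{scalar case}: $D:=\alpha_{n,p}^{-1/q}(-\Delta)^{s/2}$, and either $W=\R^n$, or $W=\Omega$ and \eqref{thick} holds. This includes \eqref{adams} for even $m$.
\item The \emph{gradient case}: $s$ is an odd integer, $D:=\alpha(s,n)^{-1/q}\nabla^s$ and $W=\R^n$.
\end{itemize}
Let $X$ be the completion of $C_c^\infty(\Omega)$ under $\|u\|:=\|Du\|_{L^p(W)}$. It is uniformly convex, and our problem is
$$S:=\sup_{u\in X,\ \|u\|\le1}\int_\Omega e^{|u|^q}dx.$$
The sharp constants are such that (see \cite{ada,mar}) for $u\in C_c^\infty(\R^n)$
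\begin{equation}\label{rep}
u(x)=\int k(y-x)\cdot Du(y)\,dy,\qquad |k(x)|^q=\frac1{|B(0,|x|)|},
\end{equation}
where $k=|k|$ in the scalar case and $k=\pm|k|\frac x{|x|}$ in the gradient case. We set $\kappa:=|k|^{q-2}k$. The deficit in Young's inequality is
$$\Y(h,a):=|h|^p-p\,a\cdot h+(p-1)|a|^q\ge0.$$

We write $B_t$ for the open ball centred at $0$ \emph{of measure $e^{-t}$}. For $j\in\mathbb Z$ let $A_j:=B_j\setminus B_{j+1}$ and $A_j^*:=B_{j-1}\setminus\bar B_{j+2}$, so that $\int_{A_j}|k|^q=1$. We use the scale-invariant norms
$$|g|_{j,r}:=\Big(\int_{A_j}\frac{|g|^r}{|\kappa|^r}|k|^q\,dy\Big)^{1/r},\qquad
\|\phi\|_{j,r}:=\|\phi(e^{-j/n}\cdot)\|_{H^{s,r}(A_0^*)},$$
where $H^{s,r}$ of an open set carries the restriction norm. Note that $|g|_{j,r}$ increases with $r$ and that $|g|_{j,p}=\|g\|_{L^p(A_j)}$.

Fix a smooth partition of unity $\eta_j=\eta_0(e^{j/n}\cdot)$ on $\R^n\setminus\{0\}$ with $\eta_j\in C_c^\infty(B_{j-1}\setminus\bar B_{j+1})$. Let $\chi_J:=\sum_{j\ge J}\eta_j$, extended by $\chi_J(0)=1$. Finally set
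$$Ig(x):=\int_{B_0}k(y-x)\cdot g(y)\,dy,\qquad m_j(g):=\int_{B_0\setminus B_j}k\cdot g\,dy.$$
The basic estimates for these objects are in Lemma \ref{dyadic}. The positive constants $C,c,\delta$ may change from line to line.

\subsection{Locating the concentration}

Let $K:=|k|\one_{B_0}$. There is a kernel $H\ge0$, with $H(x,\cdot)$ bounded in $L^q\cap L^\infty$ uniformly in $x$, such that for $u\in C_c^\infty(\Omega)$
\begin{equation}\label{point}
|u|\le T(|Du|\one_W),\qquad Tg(x):=\int\big(K(x-y)+H(x,y)\big)g(y)\,dy.
\end{equation}
Indeed, for $W=\Omega$ the Green function estimate \cite[Proposition 8]{mar} gives $|u|\le|k|*(|Du|\one_\Omega)$, and we take $H(x,y)=\one_\Omega(y)$. For $W=\R^n$, subtract from \eqref{rep} its average over $B(x,r_0)\setminus\Omega$, where $|B(x,r_0)|=2|\Omega|$. This gives \eqref{point} with $H=C(1+|x-y|)^{-1-n/q}$.

\begin{lemma}\label{kernel}
Let $|E|=e^{-t}$ with $t\ge1$, and set $\Gamma_E(y):=\fint_E(K(x-y)+H(x,y))\,dx$. Then $\Gamma_E\le Ce^{t/q}$ and
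\begin{equation}\label{gamma}
\|\Gamma_E\|_q^q\le t+C-c\fint_E\fint_E\min\{t,\log_+(e^t|x-x'|^n)\}\,dx\,dx'.
\end{equation}
\end{lemma}

\begin{proof}
Write $K=K_t+K^t$ with $K^t:=K\one_{B_t}$. Then $\|K_t\|_q^q=t$, $K_t\le e^{t/q}$ and $\|K^t\|_1=pe^{-t/p}$. The contribution of $K^t$ to $\Gamma_E$ is at most $pe^{t/q}$ and has integral $pe^{-t/p}$. This gives the first claim, and shows that dropping $K^t$ changes $\|\Gamma_E\|_q^q$ by at most $C$. By Jensen's inequality, the bounds on $H$ and $K^{q-1}\in L^1$,
$$\|\Gamma_E\|_q^q\le C+\fint_E\fint_E\big\|\tfrac12K_t(x-\cdot)+\tfrac12K_t(x'-\cdot)\big\|_q^q\,dx\,dx'.$$
Let $a=K_t(x-y)$ and $b=K_t(x'-y)$. Where $a>0$ and $|y-x|<|x-x'|/3$ we have $b\le2^{-n/q}a$, and so $(\frac{a+b}2)^q\le\frac{a^q+b^q}2-ca^q$. The integral of $a^q$ over this set is at least $\min\{t,\log_+(e^t|x-x'|^n)\}-C$.
\end{proof}

Let $^*$ denote decreasing rearrangement. If $g\ge0$ and $\|g\|_p\le1$, the lemma gives
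\begin{equation}\label{sub}
(Tg)^*(e^{-t})^q\le t+C\quad(t\ge1),\qquad\text{hence}\quad\int_\Omega e^{(Tg)^q/2}dx\le C.
\end{equation}
Thus $X$ embeds into $L^r(\Omega)$ for all $r<\infty$; the map is injective because $D$ is continuous from $L^1$ to distributions. Also, \eqref{point} extends to $X$. For $W=\R^n$ it follows that $X$ is the space in Theorem \ref{T1}.

The next proof rests on the level set count in Adams' lemma \cite{ada}, which goes back to Garsia.

\begin{prop}\label{locate}
Let $\|u_i\|\le1$ and suppose that $e^{|u_i|^q}$ is not uniformly integrable on $\Omega$. Up to a subsequence and changes of sign, there are points $x_i$, integers $L_i\to\infty$ and sets $E_i\subset x_i+B_{L_i}$ such that
$$|E_i|\ge ce^{-L_i},\qquad u_i\ge(L_i-C)^{1/q}\ \text{ on }E_i.$$
\end{prop}

\begin{proof}
Let $\|u\|\le1$, $g:=|Du|\one_W$ and $\lambda(t):=t+C_0-u^*(e^{-t})^q$. For $C_0$ large we have $\lambda(t)\ge1$ for all $t\ge1$. We claim that
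\begin{equation}\label{count}
|\{t\ge1:\lambda(t)\le\ell\}|\le C\ell\qquad\text{for }\ell\ge1.
\end{equation}
Let $t<t'=t+d$ belong to this set, with $t\ge C_1\ell$, and put $\bar t:=t+C_0$. Let $E,E'$ be sets of measure $e^{-t},e^{-t'}$ on which $|u|$ is largest. Let $Y$ be a set of measure $e^{-t}$ on which $g$ is largest, and $\vartheta:=\int_Yg^p$. Then
$$(\bar t-\ell)^{1/q}\le\int\Gamma_E\,g\le\bar t^{1/q}(1-\vartheta)^{1/p}+C\vartheta^{1/p}.$$
Multiplying by $\bar t^{1/p}$ we get $\bar t\vartheta/p\le\ell+C(\bar t\vartheta)^{1/p}$, so $\vartheta\le C\ell/\bar t$.

Next average \eqref{point} over $E'$, splitting the kernel into $K_t+H$, $K^t-K^{t'}$ and $K^{t'}$. The first two parts contribute at most $\bar t^{1/q}$ and $d^{1/q}\vartheta^{1/p}$. The average of the third is bounded by $pe^{t'/q}$ and has integral $pe^{-t'/p}$, so it contributes at most $pe^{t'/q}\int_0^{e^{-t'}}g^*\le p\vartheta^{1/p}$. Hence
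$$(\bar t+d-\ell)^{1/q}\le\bar t^{1/q}+C(d+1)^{1/q}(\ell/\bar t)^{1/p}.$$
Taking $q$-th powers, $d-\ell\le C(d+1)^{1/q}\ell^{1/p}+C(d+1)C_1^{-q/p}$. For $C_1$ large this gives $d\le C\ell$, and \eqref{count} follows.

By \eqref{count} we have $\int_1^\infty e^{-\lambda/2}dt\le C$, and so for $\tau\ge1$
$$\int_0^{e^{-\tau}}e^{(u^*)^q}=e^{C_0}\int_\tau^\infty e^{-\lambda(t)}dt\le C\exp\Big(-\frac12\inf_{t\ge\tau}\lambda(t)\Big).$$
Our assumption therefore gives, along a subsequence, $t_i\to\infty$ and sets of measure $e^{-t_i}$ on which $|u_i|^q\ge t_i-C$. For these sets the double average in \eqref{gamma} is bounded. So half of each set lies in a ball of measure $Ce^{-t_i}$, and on half of that part $u_i$ has constant sign.
\end{proof}

\subsection{The two profiles}

Suppose that $B_0\subset W$. Fix $\theta\in C_c^\infty$ equal to $1$ near $0$ with $B_1+\operatorname{supp}\theta\subset B_0$, and let $k_1:=(1-\theta)k$. Both $k_1$ and $D^*k_1$ are bounded with all their derivatives. By \eqref{rep} and density, every $v\in X$ satisfies
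\begin{equation}\label{local}
\begin{gathered}
v=I(Dv)+Pv\quad\text{in }B_1,\\
Pv(x):=\int D^*k_1(y-x)v(y)\,dy-\int_{B_0}k_1(y-x)\cdot Dv(y)\,dy.
\end{gathered}
\end{equation}
Every $C^l$-norm of $Pv$ is at most $C_l(\|v\|_1+\|Dv\|_{L^1(B_0)})$. By translation, scaling and Lemma \ref{dyadic}(b), $X$ embeds into $H^{s,p}_{\rm loc}(W)$.

\begin{prop}\label{profiles}
In the situation of Proposition \ref{locate} set
$$v_i:=L_i^{1/p}u_i(x_i+\cdot),\qquad f_i:=\one_{W-x_i}Dv_i,\qquad w_i:=v_i(e^{-L_i/n}\cdot)-L_i.$$
After dilating and translating $\Omega$ and passing to a subsequence, we have $x_i\to0$, $B_{-1}\subset W$, and the following.
\begin{itemize}
\item[(i)] $\int_{B_0\setminus B_{L_i}}\Y(f_i,k)\le C$.
\item[(ii)] $w_i\to w$ in $L^1_{\rm loc}(\R^n)$. For $1\le r<\infty$ we have $e^{qw}\in L^r(B_0)$ and
$$\Big(\fint_{A_{-l}}e^{rqw}\Big)^{1/r}\le C_re^{-(1+\delta)l}\qquad(l\ge1).$$
Moreover $\limsup_i\int_\Omega e^{|u_i|^q}\le|\Omega|+M$, where $M:=\int_{\R^n}e^{qw}\in(0,\infty)$.
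\item[(iii)] $v_i\rightharpoonup G\in L^2(\Omega)$ weakly in $L^2$, and $f_i\rightharpoonup f$ weakly in $L^p(B_J^c)$ for every $J$. We have $f=DG$ in $W$ and $\int_{B_0}\Y(f,k)<\infty$. Formula \eqref{local} holds for $G$, and $Pv_i\to PG$ uniformly in $B_1$. Finally $(1-\chi_J)G\in X$ for every $J\ge3$.
\end{itemize}
\end{prop}

\begin{proof}
We write $L=L_i$. Note that $\|f_i\|_p^p\le L$ and that $v_i\ge L-C$ on $E_i-x_i$.

\step{Step 1: first bounds.}
Let $\Gamma:=\Gamma_{E_i}(x_i+\cdot)$. Then $\int\Gamma|f_i|\ge L-C$ and $\|\Gamma\|_q^q\le L+C$, so
\begin{equation}\label{first}
\int_{\R^n}\Y(|f_i|,\Gamma)\le C.
\end{equation}
Up to a term bounded in $L^q$, $\Gamma$ is at most $C\min\{|k|,e^{L/q}\}\one_{B_{-n}}$. Since $|f_i|^p\le2\Y(|f_i|,\Gamma)+C\Gamma^q$, we get
\begin{equation}\label{annuli}
\|f_i\|_{L^p(B_0^c\cup B_L)}+\sup_j|f_i|_{j,p}\le C,\qquad\|f_i\|_{L^1(B_J)}\le Ce^{-J/q}\quad(J\ge0).
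\end{equation}
In \eqref{point} split $f_i$ into its parts inside and outside $B_{J+1}$. The potential of the inner part is bounded in $L^1(\Omega-x_i)$, and is at most $C_J$ outside $B_J$. To the outer part we apply \eqref{sub}. Thus
\begin{equation}\label{outside}
\|v_i\|_1\le C,\qquad\int_{(\Omega-x_i)\setminus B_J}e^{c_J|v_i|^q}\le C_J.
\end{equation}

If $W=\Omega$, then \eqref{first} also bounds the integral of $\Gamma^q$ over the complement of $\Omega-x_i$, while $\liminf_i\Gamma\ge|k|$ in $B_0$. By Fatou's lemma $|x_i|\to\infty$ is impossible, since then $|(\Omega-x_i)\cap B_0|\to0$. By Fatou's lemma and \eqref{thick}, every limit point of $x_i$ lies in $\Omega$. The problem is invariant under dilations, which only shift $L_i$ by a constant. So in all cases we may assume that $B_{-2}\subset W-x_i$. Then \eqref{local} applies to $v_i$, and $Pv_i$ is bounded in every $C^l$.

\step{Step 2: proof of (i).}
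Write $m_j:=m_j(f_i)$. By H\"older's inequality $|m_j|\le L$ for $j\le L$. By \eqref{annuli} and Lemma \ref{dyadic}(b),
\begin{equation}\label{osc}
\sup_{j\ge2}\|v_i-m_j\|_{j,p}+\|v_i(e^{-L/n}\cdot)-m_L\|_{H^{s,p}(B_0)}\le C.
\end{equation}
Averaging over $E_i-x_i$ gives $m_L\ge L-C$. Hence $\int_{B_0\setminus B_L}\Y(f_i,k)\le p(L-m_L)\le C$.

\step{Step 3: proof of (ii).}
By (i) and \eqref{Y1}, for $0\le l\le j\le L$ and every $\ve>0$,
\begin{equation}\label{lin}
|m_j-m_l-(j-l)|\le\ve(j-l)+C_\ve.
\end{equation}
Comparing $m_j$ with $m_0=0$ and with $m_L$, we get $|m_j|\le j+\ve\min\{j,L-j\}+C_\ve$. Since $t^q\le t-c\min\{t,1-t\}$ on $[0,1]$, a small $\ve$ gives
$$L^{1-q}|m_j|^q\le j-\delta\min\{j,L-j\}+C.$$
Moreover
$$L^{1-q}|v_i|^q\le L^{1-q}|m_j|^q+C|v_i-m_j|+CL^{1-q}|v_i-m_j|^q.$$
The left side equals $|u_i(x_i+\cdot)|^q$. By \eqref{osc} and \eqref{tru}, for each $r<\infty$ and all large $i$,
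\begin{equation}\label{neck}
\Big(\fint_{x_i+A_j}e^{r|u_i|^q}\Big)^{1/r}\le C_re^{j-\delta\min\{j,L-j\}}\qquad(2\le j\le L).
\end{equation}
For $j=L$ the same holds with $B_L$ in place of $A_L$.

By \eqref{osc}, \eqref{lin} and Rellich's theorem, a subsequence of $w_i$ converges to some $w$ in $L^1_{\rm loc}$ and a.e. Then $L^{1-q}|L+w_i|^q-L\to qw$ a.e., and the bounds on $e^{qw}$ follow from \eqref{neck} and Fatou's lemma.

Now fix $J$ and split $\int_\Omega e^{|u_i|^q}$ into three parts. The integral over $x_i+B_{L-J}$ tends to $\int_{B_{-J}}e^{qw}$, by \eqref{neck} with $r=2$. The integral over $x_i+(B_J\setminus B_{L-J})$ is at most $Ce^{-\delta J}$. The rest is at most $|\Omega|+o(1)$ by \eqref{outside}. Letting $J\to\infty$ proves (ii).

\step{Step 4: proof of (iii).}
By \eqref{annuli} and \eqref{osc} we have $\|v_i\|_{j,p}\le Cj$ for $j\ge2$. With \eqref{outside} this bounds $v_i$ in $L^2$. For a fixed large $j$, \eqref{osc} and \eqref{lin} give $\fint_{A_j}v_i\ge1$, so $|A_j\cap(\Omega-x_i)|\ge c$. As $|\Omega|<\infty$, the points $x_i$ are bounded, and we may assume that $x_i\to0$.

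Along a subsequence $v_i(\cdot-x_i)\rightharpoonup G$ in $L^2(\Omega)$. By \eqref{annuli}, also $f_i\rightharpoonup f$ in each $L^p(B_J^c)$ and in $L^1(B_0)$. We can thus pass to the limit in \eqref{local} and, by convexity, in (i).

Finally, the translate by $x_i$ of $(1-\chi_J)v_i$ belongs to $X$. For $W=\R^n$ this is clear, and for $W=\Omega$ it holds because $\chi_Jv_i\in H^{s,p}$ has compact support in $\Omega-x_i$. These translates are bounded in $X$ by Lemma \ref{dyadic}(d). Hence their weak limit $(1-\chi_J)G$ lies in $X$.
\end{proof}

\section{Test functions and proof of Theorems \ref{T1} and \ref{T2}}\label{sec:test}

We keep the notation of Proposition \ref{profiles}. Let $N$ be a large multiple of $4$; no constant below depends on $N$. Set
$$M_N:=\int_{B_{-N/2}}e^{qw}\ge M-Ce^{-\delta N},\qquad\sigma:=M_N^{-1}e^{qw}\one_{B_{-N/2}}.$$
In the scalar case let $\rho:=\sigma$. In the gradient case let $\rho$ be the symmetric decreasing rearrangement of $\sigma$. As $N\to\infty$, $\rho$ converges in $L^1$ to a probability density that is positive a.e. Moreover
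\begin{equation}\label{entropy}
\int\rho\log\rho=q\int\sigma w-\log M_N,\qquad\Big|\int\sigma w\Big|\le C.
\end{equation}
The last bound follows from Proposition \ref{profiles}(ii) and $|w|e^{qw}\le C_\ve(e^{(1-\ve)qw}+e^{2qw})$.

For $L\ge2N$ let $\rho_L:=e^L\rho(e^{L/n}\cdot)$, which is supported in $B_{L-N/2}$, and let $a_L:=k*\rho_L$. Then
\begin{gather}
|a_L|\le C\min\{|k|,e^{L/q}\},\label{a1}\\
|a_L-k|\le Ce^{-(L-N/2-j)/n}|k|\quad\text{on }A_j,\ j\le L-3N/4,\label{a2}\\
\int_{A_j}k\cdot|a_L|^{q-2}a_L\to1\quad\text{as }L-j\to\infty,\text{ uniformly in }N.\label{a3}
\end{gather}
To see this, rescale to $L=0$. The convolution $k*\rho$ is bounded because $\rho$ is bounded in $L^1\cap L^{2p}$. For large $|y|$, the region $|x-y|\ge|y|/2$ contributes at most $C|k(y)|$ to $k*\rho(y)$. So does its complement, by H\"older's inequality and Proposition \ref{profiles}(ii), or by $\rho\le|k|^q$ in the gradient case. This gives \eqref{a1}. The mean value theorem gives \eqref{a2}. Finally $k*\rho_l\to k$ in $L^1(A_0)$ as $l\to\infty$, uniformly in $N$, because the densities $\rho$ are tight. Together with \eqref{a1} this gives \eqref{a3}.

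Define
\begin{gather*}
\mathcal E:=\int_{B_0}\Y(f,k)+\int_{W\setminus B_0}|f|^p-p\,PG(0),\\
\gamma_{N}(L):=(p-1)\Big(L-\int_{B_0}|a_L|^q\Big),\qquad\gamma_N:=\gamma_N(2N).
\end{gather*}
By scaling and \eqref{a2}, $\gamma_N(L)=\gamma_N+O(e^{-\delta N})$ for all $L\ge2N$.

\begin{lemma}\label{lower}
We have $\mathcal E+\gamma_N\le-p\int\sigma w+Ce^{-\delta N}$.
\end{lemma}

\begin{proof}
Fix $N$ and let $L=L_i$. Put $\sigma_L:=e^L\sigma(e^{L/n}\cdot)$ and
$$\Theta_i:=|f_i|^p-p(k*\sigma_L)\cdot f_i+(p-1)|a_L|^q.$$
By $\|f_i\|_p^p\le L$ and \eqref{local},
\begin{align*}
-p\int\sigma w_i&\ge\|f_i\|_p^p-p\int\sigma_Lv_i+(p-1)L\\
&=\int_{B_0}\Theta_i+\int_{B_0^c}|f_i|^p-p\int\sigma_LPv_i+\gamma_N(L).
\end{align*}
It remains to show that $\liminf_i\int_{B_0}\Theta_i\ge\int_{B_0}\Y(f,k)$. By Proposition \ref{profiles}(i) we can choose $J=J_i\in[L/3,L/2]$ with $\int_{A_J}\Y(f_i,k)\to0$. By \eqref{a2}, which also holds for $k*\sigma_L$, and by weak lower semicontinuity,
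$$\liminf_i\int_{B_0\setminus B_J}\Theta_i=\liminf_i\int_{B_0\setminus B_J}\Y(f_i,k)\ge\int_{B_0}\Y(f,k).$$
In the scalar case $\Theta_i\ge0$, and we are done.

In the gradient case $f_i$ is a gradient, $\kappa$ is the gradient of a radial function, and $|f_i-\kappa|_{J,p}\to0$ by \eqref{Y1}. Poincar\'e's inequality on $A_J$ and a cut-off give $\phi\in W_0^{1,p}(B_J)$ with $\nabla\phi=f_i$ in $B_{J+1}$ and $|\nabla\phi-f_i|_{J,p}\to0$. Replacing $f_i$ by $\nabla\phi$ changes $\int_{B_J}\Theta_i$ by $o(1)$. Now $\operatorname{div}k$ is a multiple of $|x|^{s-1-n}$, or of $\delta_0$ if $s=1$. Let $\phi^\sharp$ be the symmetric decreasing rearrangement of $|\phi|$. The inequalities of Riesz and P\'olya-Szeg\H o give
$$\Big|\int(k*\sigma_L)\cdot\nabla\phi\Big|\le\Big|\int a_L\cdot\nabla\phi^\sharp\Big|\le\|a_L\|_{L^q(B_J)}\|\nabla\phi\|_p.$$
By Young's inequality $\int_{B_J}\Theta_i\ge-o(1)$.
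\end{proof}

The next proposition is the main step.

\begin{prop}\label{glue}
Along a sequence $N\to\infty$ there are $v\in X$ such that, with $L:=2N$ and $\bar v:=\int\rho_Lv$,
\begin{gather}
\|v\|^p-p\bar v+(p-1)L\le\mathcal E+\gamma_N+o(1/N),\label{upper}\\
\bar v\le CN,\qquad\int_{\{|v-\bar v|\ge1\}}\rho_L\ge c.\label{spread}
\end{gather}
\end{prop}

\begin{proof}
We write $a:=a_L$ and $F:=|a|^{q-2}a$.

\step{Step 1: choice of the parameters.}
For $j\ge0$ let $b_j:=\int_{A_j}\Y(f,k)$ and $\beta_j:=\sum_{l\ge j}b_l$, so that $\beta_j\to0$. There are infinitely many $N_0$ with
$$\beta_{N_0}\le32^3(\beta_{32N_0}+N_0^{-2}).$$
Otherwise $\beta_{32j}<32^{-3}\beta_j$ and $\beta_j>j^{-2}$ for all large $j$, which is absurd. For such $N_0$ set $\omega^p:=\beta_{N_0}+N_0^{-2}$, so that $\omega\to0$. By averaging we find a multiple of four $N\in[4N_0,8N_0]$ such that
\begin{equation}\label{choice}
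\beta_{N/4}+N^{-2}\le\omega^p\le C_*(\beta_{4N}+N^{-2}),\qquad\sum_{|l-N|\le\sqrt N}b_l=o(\omega^p),
\end{equation}
where $C_*\ge1$ is an absolute constant. Fix $\ve:=1/(12C_*)$.

For $\Lambda\ge\Lambda_0$ let
$$Z:=\{y\in B_0:|f|>\Lambda|\kappa|\},\qquad f':=f\one_Z,\qquad f'':=f\one_{B_0\setminus Z}.$$
If the integer $\Lambda_0$ is large, then by \eqref{a1} we have on $Z$, for all $|t|\le2$,
\begin{equation}\label{onZ}
|k||f|\le|f|^p\le2\Y(f,k),\qquad\Y(F+tf,a)\le(|t|^p+\ve)\Y(f,k).
\end{equation}
We may increase $\Lambda_0$ in Step 4. Among the numbers $\Lambda=\Lambda_0^{3^l}$, $0\le l<\Lambda_0$, there is one with
\begin{equation}\label{gap}
\int_{B_{N/4}\cap\{\Lambda|\kappa|<|f|\le\Lambda^3|\kappa|\}}|f|^p\le2\omega^p/\Lambda_0.
\end{equation}
Along a subsequence $\Lambda$ is independent of $N$. In this proof, constants called $C'$ are independent of $\Lambda_0$ and $\Lambda$.

\step{Step 2: definition of $v$.}
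We split $G=U+z$, where $z:=If'-\int k\cdot f'$. Lemma \ref{dyadic}(b), \eqref{choice} and \eqref{onZ} give
\begin{equation}\label{z}
\|z\|_{j,p}\le C\quad(j\in\mathbb Z),\qquad\|z\|_{j,p}\le C\omega\quad(j\ge N/2).
\end{equation}
In $B_1$ we have $U=If''+PG+\text{const}$, and $|f''|\le\Lambda|\kappa|$. With $U_j:=m_j(f'')$, Lemma \ref{dyadic}(b), \eqref{Y1} and \eqref{onZ} give for $j\ge2$
$$\|U-U_j\|_{j,2p}+|U_{j+1}-U_j|\le C,\qquad U_j=j+o(j).$$
By Lemma \ref{dyadic}(a) and a Neumann series, $\|1/U-1/U_j\|_{j,2p}\le Cj^{-2}$ for large $j$.

Next let $g:=(F-f'')\one_{B_N}$, $R:=Ig$ and $R_j:=m_j(g)$. Since $|g|\le C|\kappa|\one_{B_N}$,
$$\|R-R_j\|_{j,2p}\le Ce^{-\delta(N-j)_+},\qquad|R_{j+1}-R_j|\le C,\qquad R_j=0\ \text{ for }j\le N.$$
By \eqref{a1} and \eqref{a3}, uniformly in $j\ge N$,
\begin{equation}\label{UR}
U_j+R_j=U_N+\int_{B_N\setminus B_j}k\cdot F=\min\{j,2N\}+o(N).
\end{equation}
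With $\chi:=\chi_{N/2}$ we define
$$\mu:=\frac{\chi R}U,\qquad v:=(1+\mu)G=G+\chi R+\mu z.$$
Let $\mu_j:=R_j/U_j$ for $j\ge N$ and $\mu_j:=0$ for $j<N$. The estimates above show that $\mu$ is bounded and that
\begin{gather}
\|\mu-\mu_j\|_{j,2p}+|\mu_{j+1}-\mu_j|\le C\nu_j,\qquad\nu_j:=\frac{e^{-\delta(N-j)_+}}{\max\{j,N\}}\quad(j\in\mathbb Z),\label{mu1}\\
1+\mu_j=\min\{1,2N/j\}+o(1)\quad\text{uniformly in }j\ge N.\label{mu2}
\end{gather}

\step{Step 3: computation of $Dv$.}
In $W\setminus\{0\}$ write $Dv=h+\xi$, where
$$h:=f\ \text{ outside }B_N,\qquad h:=F+(1+\mu_j)f'\ \text{ on }A_j,\ j\ge N.$$
With $\Psi_a$ and $C_\ve$ as in \eqref{Y2}, we claim that
\begin{equation}\label{claim}
\begin{gathered}
\|\xi\|_{L^p(W)}\le C,\qquad\|\xi\|_{L^p(W\setminus B_{N/2})}\le Ce^{-\delta N},\\
C_\ve\int_{B_{N/2}}\Psi_a(\xi)\le\ve\omega^p+o(1/N).
\end{gathered}
\end{equation}
On functions supported in $B_0$ we have $DI=\mathrm{Id}-\Q$. Here $\Q=0$ in the scalar case, and $\Q=\mathrm{Id}-\nabla\Delta^{-1}\operatorname{div}$ in the gradient case. On $A_j$ we have $h=f+g+\mu_jf'$, and therefore $\xi=\xi_1+\xi_2$ with
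$$\xi_1:=-\sum_{l<N/2}D(\eta_lR)+\sum_{l\in\mathbb Z}D\big(\eta_l(\mu-\mu_j)z\big),\qquad\xi_2:=-\Q g-\mu_j\Q f'.$$
The operator $D$ may be applied termwise because the underlying series converge in $L^1((1+|x|)^{-n-s}dx)$. By Lemma \ref{dyadic}(a),(c) and \eqref{mu1},
$$|\xi_1|_{j,p}\le C\sum_{l<N/2}e^{-\delta|l-j|-\delta(N-l)}+C\sum_le^{-\delta|l-j|}\|z\|_{l,p}\sum_{l'=\min\{l,j\}}^{\max\{l,j\}}\nu_{l'}.$$
We take the exponent in the definition of $\nu_j$ much smaller than the one displayed here. By \eqref{z}, the terms with $l\ge N/2$ then sum to at most $C\omega\nu_j$. For $l<N/2$ we have $|l-j|+(N-j)_+\ge N/2$, which yields an extra factor $e^{-cN}\le\omega$ after decreasing that exponent once more. Hence
$$|\xi_1|_{j,p}\le C\omega\nu_j.$$
Since $|F|\le C'|\kappa|$, every field $\zeta$ satisfies
\begin{equation}\label{Psi}
\int_{A_j}\Psi_a(\zeta)\le C'|\zeta|_{j,p}^p+C'\one_{\{p>2\}}|\zeta|_{j,2}^2.
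\end{equation}
Therefore $\int\Psi_a(\xi_1)\le C\omega^pN^{1-p}+C\omega^2/N=o(\omega^p)+o(1/N)$. This proves \eqref{claim} in the scalar case.

\step{Step 4: the term $\xi_2$ in the gradient case.}
The argument is in the spirit of the decomposition lemma of \cite{FMP}. The operator $\Q$ is a Calder\'on-Zygmund operator with kernel $O(|x|^{-n})$. Hence
\begin{equation}\label{CZ}
|\Q\zeta|_{j,r}^r\le C'\sum_le^{-\delta|l-j|}|\zeta|_{l,r}^r\qquad(1<r<\infty).
\end{equation}
It annihilates radial fields, in particular $F\one_{B_N}$, $\kappa\one_{B_N}$ and $\kappa\one_{B_0}$. Set
$$d:=f''-\kappa\one_{B_0},\qquad d_0:=\Q(f\one_{B_0})=\Q d+\Q f'.$$
As $f$ is a gradient, $d_0$ is free of divergence and of curl in $B_0$. So it is harmonic there, and $|d_0|_{j,r}\le Ce^{-j/p}$ for $j\ge1$. On $A_j$ we have
$$\xi_2=\xi_3+\one_{B_N}\big(d_0-(1+\mu_j)\Q f'\big),\qquad\xi_3:=\Q(d\one_{B_N})-\one_{B_N}\Q d.$$

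The field $\xi_3$ equals $\Q(d\one_{B_N})$ outside $B_N$ and $-\Q(d\one_{B_N^c})$ inside. For $r\ge2$ we have $|d|_{l,r}^r\le Cb_l$ by \eqref{Y0}. So \eqref{CZ} and \eqref{choice} give
$$|\xi_3|_{j,r}^r\le Ce^{-\delta|j-N|}\sum_le^{-\delta|l-N|}b_l=e^{-\delta|j-N|}o(\omega^p)\qquad(r\ge2).$$
For $p\ge2$, \eqref{Psi} now gives $\int\Psi_a(\xi_3)=o(\omega^p)$. The same holds for $p<2$. Indeed, for $j\le5N/4$ we have $|F|\ge c|\kappa|$ by \eqref{a2}, so $\int_{A_j}\Psi_a(\xi_3)\le C|\xi_3|_{j,2}^2$. The remaining $j$ contribute $O(e^{-\delta N})$ by \eqref{Psi}.

To estimate $\Q f'$, write $f'=d_1+d_2$, where $d_2$ is the part on $\{|f|>\Lambda^3|\kappa|\}$. Then
$$|\Q f'|\le\min\{|\Q d|,|\Q d_2|\}+|\Q d_1|+|d_0|.$$
Let $r:=(p+1)/2$. For $x,y\ge0$ we have $\min\{x,y\}^p\le\Lambda^{-2p}x^{2p}+\Lambda^{2(p-r)}y^r$. By \eqref{Y0} and \eqref{onZ},
$$|d|_{l,2p}^{2p}\le C'\Lambda^pb_l,\qquad|d_2|_{l,r}^r\le2\Lambda^{3(r-p)}b_l.$$
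Using \eqref{CZ}, \eqref{choice} and \eqref{gap} we conclude that
$$\sum_{j\ge N}|\Q f'|_{j,p}^p\le C'(\Lambda^{-p}+\Lambda^{r-p}+\Lambda_0^{-1})\omega^p+Ce^{-\delta N}.$$
If $p>2$, then also $|f'|_{l,2}^2\le2\Lambda^{2-p}b_l$, so that $\sum_{j\ge N}|\Q f'|_{j,2}^2\le C'\Lambda^{2-p}\omega^p+Ce^{-\delta N}$. By \eqref{mu2} and \eqref{Psi}, the claim \eqref{claim} follows if $\Lambda_0$ is large enough.

\step{Step 5: $v$ belongs to $X$.}
For $J>N$ we have
$$(1-\chi_J)v=(1-\chi_J)G+\big[(1-\chi_J)\mu\big]\big[(1-\chi_{J+2})G\big].$$
The first bracket lies in $H^{s,2p}(\R^n)$ and has compact support in $B_1$. The second lies in $X$. If $W=\R^n$, multiplication by the first bracket is continuous on $H^{s,p}$ and maps $C_c^\infty(\Omega)$ into $X$, so it preserves $X$. If $W=\Omega$, the product lies in $H^{s,p}$ and has compact support in $\Omega$. In both cases $(1-\chi_J)v\in X$.

In $B_{N/2}$ we have $v=U+R+(1+\mu)z$. Hence $\sup_{j\ge2}\|v\|_{j,p}<\infty$ by \eqref{z} and \eqref{UR}. Also $\|h+\xi\|_{L^p(W)}^p\le CN$. By Lemma \ref{dyadic}(d), $(1-\chi_J)v$ is bounded in $X$ as $J\to\infty$. Thus $v\in X$ and $\|v\|^p\le CN$.

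\step{Step 6: proof of \eqref{upper}.}
By \eqref{local}, the left side of \eqref{upper} equals
$$\int_{B_0}\Y(Dv,a)+\int_{W\setminus B_0}|Dv|^p-p\int\rho_LPv+\gamma_N.$$
We have $\|v-G\|_1+\|Dv-f\|_{L^1(B_0)}\le Ce^{-\delta N}$, so $\int\rho_LPv=PG(0)+O(e^{-\delta N})$. By \eqref{claim} and \eqref{a2}, at a cost $O(e^{-\delta N})$ we may replace $Dv$ by $f$ outside $B_{N/2}$, and $a$ by $k$ in $B_0\setminus B_N$. It therefore suffices to show that
\begin{equation}\label{goal}
\int_{B_{N/2}}\Y(Dv,a)\le\beta_{N/2}+o(1/N).
\end{equation}
In $B_N\setminus Z$ we have $\Y(h,a)=\Y(F,a)=0$. In $B_N\cap Z$ we use \eqref{onZ} and \eqref{mu2}, noting that $(2N/j)^p\le\frac12$ for $j\ge4N$. This gives
$$\int_{B_{N/2}}\Y(h,a)\le\beta_{N/2}-\tfrac12\beta_{4N}+2\ve\beta_N+Ce^{-\delta N}.$$
By \eqref{Y2}, \eqref{claim}, \eqref{choice} and the choice of $\ve$,
$$\int_{B_{N/2}}\Y(Dv,a)\le\beta_{N/2}-\tfrac12\beta_{4N}+6\ve\omega^p+o(1/N)\le\beta_{N/2}+\tfrac12N^{-2}+o(1/N).$$
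This proves \eqref{goal}.

\step{Step 7: proof of \eqref{spread}.}
By \eqref{local} and \eqref{a1}, $\bar v\le\|a\|_{L^q(B_0)}\|v\|+C\le CN$. On $A_j$, $j\ge N$, we have $|U+R-U_j-R_j|\le C_1$. By the first equality in \eqref{UR}, \eqref{a1} and \eqref{a3}, there is $l$ independent of $N$ such that
$$(U_L+R_L)-(U_{L-l}+R_{L-l})\ge2C_1+4.$$
Hence $|U+R-\bar v|\ge2$ on all of $A_L$ or on all of $A_{L-l}$. By \eqref{z}, for large $N$ we have $|(1+\mu)z|\le1$ on at least half of that annulus. Since $\rho$ converges in $L^1$ to an a.e. positive function, \eqref{spread} follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $u_i$ be a maximizing sequence for $S$, and suppose that $e^{|u_i|^q}$ is not uniformly integrable. Then $S\le|\Omega|+M$ by Proposition \ref{profiles}.

Take $v$ and $L=2N$ from Proposition \ref{glue}. By Lemma \ref{lower},
$$\|v\|^p-p\bar v+(p-1)L\le-p\int\sigma w+o(1/N).$$
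In particular $\bar v\to\infty$, by \eqref{entropy}. By Young's inequality,
$$\Big(\frac{\bar v}{\|v\|}\Big)^q\ge q\bar v-(q-1)\|v\|^p\ge L+q\int\sigma w-o(1/N).$$
For $\bar v\ge2$ and $t\in\R$, strict convexity gives
$$|t|^q\ge\bar v^q+q\bar v^{q-1}(t-\bar v)+c\,\bar v^{q-2}\one_{\{|t-\bar v|\ge1\}}.$$
Let $\tilde u:=v/\|v\|$. By \eqref{spread}, for large $N$,
$$\int\rho_L|\tilde u|^q\ge\Big(\frac{\bar v}{\|v\|}\Big)^q\Big(1+\frac c{N^2}\Big)\ge L+q\int\sigma w+\frac cN.$$
Jensen's inequality and \eqref{entropy} now yield
$$\int_{B_{3N/2}}e^{|\tilde u|^q}\ge\exp\Big(\int\rho_L|\tilde u|^q-\int\rho_L\log\rho_L\Big)\ge M_Ne^{c/N}.$$
Consequently, for large $N$,
$$S\ge|\Omega|+\int_{\R^n}\big(e^{|\tilde u|^q}-1\big)\ge|\Omega|+(M-Ce^{-\delta N})e^{c/N}-e^{-3N/2}>|\Omega|+M,$$
a contradiction.

Hence $e^{|u_i|^q}$ is uniformly integrable. A subsequence of $u_i$ converges to some $u$ weakly in $X$, and a.e. because $X$ embeds into $H^{s,p}_{\rm loc}(W)$. By Vitali's theorem $\int_\Omega e^{|u|^q}=S$. As $S>|\Omega|$, we have $u\ne0$. Then $\|u\|=1$, since otherwise $u/\|u\|$ would give a larger value. By uniform convexity the convergence is strong.
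\end{proof}

\section{Sets of infinite measure and proof of Theorem \ref{T3}}\label{sec:inf}

The lower bound follows from $\min\{1,t^p\}e^{\alpha t^q}\ge ct^p$. For the upper bound we use $D$ and $k$ from Section \ref{sec:conc}, with $W=\R^n$. We may assume that $\lambda_1>0$ and, after a dilation, that $\|u\|_p\le\|Du\|_p$ on $C_c^\infty(\Omega)$. All constants now depend only on $n$ and $p$. By Fatou's lemma it suffices to bound $\int\min\{1,|u|^p\}e^{|u|^q}$ for $u\in C_c^\infty(\Omega)$ with $\|Du\|_p\le1$.

\step{Step 1: a measure on the complement.}
Let $Q$ be a unit cube with centre $x_0$, let $r_0\ge\sqrt n$, and set $E:=\bar B(x_0,r_0)\setminus\Omega$. Let $\zeta\in C_c^\infty(B(x_0,r_0))$ be a rescaled standard cut-off. If a Schwartz function $\phi$ equals $1$ near $E$, then $\zeta(1-\phi)\in C_c^\infty(\Omega)$, and the Poincar\'e inequality gives
$$cr_0^{n/p}\le C+C\|\phi\|_{H^{s,p}}.$$
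Fix $r_0=r_0(n,p)$ so large that this forces $\|\phi\|_{H^{s,p}}\ge1$. By fact (C) in the Appendix, $E$ carries a probability measure $\nu$ such that $\||k|*\nu\|_{L^q(B')}\le C$, where $B':=B(x_0,3r_0)$. Note that $\int u\,d\nu=0$.

\step{Step 2: a pointwise bound.}
We claim that there is $g\ge0$ with $\|g\|_p\le1$, vanishing outside a set of measure at most $C$, such that
\begin{equation}\label{split}
u\le|k|*g+C(1-\|g\|_p^p)^{1/p}\quad\text{in }Q.
\end{equation}
In the scalar case $u(x)=\int(k(\cdot-x)-k*\nu)Du$, and for $x\in Q$ the kernel is bounded in $L^q(\R^n\setminus B')$. Since $k\ge0$ and $k*\nu\ge0$, the function $g:=(Du)_+\one_{B'}$ satisfies $u\le k*g+C\|Du-g\|_p$ in $Q$. This gives \eqref{split}.

In the gradient case with $s\ge3$, write $u=\mathcal K*\phi$, where $\mathcal K:=|\operatorname{div}k|=c|x|^{s-1-n}$, $\phi\in C_c^\infty(\Omega)$ and $\nabla\phi=\pm Du$. Let $t\ge0$ be minimal with $|\{\phi>t\}|\le1$, and set
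$$\psi:=\min\{\phi,t\},\qquad g:=|\nabla(\phi-t)_+|.$$
With $p^*:=n/(s-1)$, Sobolev's inequality gives
$$t\le\|\psi\|_{p^*}\le C\|\nabla\psi\|_p\le C(1-\|g\|_p^p)^{1/p}.$$
Since $\mathcal K*\nu\ge0$ and $\mathcal K*(\phi-t)_+\le|k|*g$, we have
$$u(x)\le|k|*g(x)+\int\big(\mathcal K(\cdot-x)-\mathcal K*\nu\big)\psi.$$
Take $\zeta'\in C_c^\infty(B')$ with $0\le\zeta'\le1$ and $\zeta'=1$ on $B(x_0,2r_0)$. The part $(1-\zeta')\psi$ contributes at most $C\|\psi\|_{p^*}$ to the last integral, because there the kernel is $O(|y-x_0|^{s-2-n})$. For the other part, $\int\mathcal K(\cdot-x)\zeta'\psi\le Ct$ and
$$\Big|\int(\mathcal K*\nu)\zeta'\psi\Big|\le\int(|k|*\nu)|\nabla(\zeta'\psi)|\le C\|\nabla\psi\|_p.$$
This proves \eqref{split}. If $s=1$, then $u=c\phi$ and $u\le|k|*g+ct$. Here $t\le\|\psi\|_p\le C\|\nabla\psi\|_p$ by the Poincar\'e inequality, and \eqref{split} follows again.

\step{Step 3: summation.}
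By \eqref{split} and H\"older's inequality in $\R^2$, we have $u_+^q\le(|k|*g/\|g\|_p)^q+C$ in $Q$, the first term being absent if $g=0$. The same applies to $-u$. Fact (A) then gives $\int_Qe^{|u|^q}\le C$.

If $\|u\|_{H^{s,p}(Q)}$ is below a small constant, then \eqref{tru} gives
$$\int_Q|u|^pe^{|u|^q}\le C\|u\|_{L^{2p}(Q)}^p\le C\|u\|_{H^{s,p}(Q)}^p.$$
So in every case $\int_Q\min\{1,|u|^p\}e^{|u|^q}\le C\|u\|_{H^{s,p}(Q)}^p$. We sum over a tiling of $\R^n$ by unit cubes, using fact (D) and $\|u\|_{H^{s,p}(\R^n)}\le C$. \qed

\section{Open questions}\label{sec:open}

Two questions remain for nonlocal operators when $W=\Omega$. We do not know whether \eqref{thick} can be removed from Theorem \ref{T2}. We used it only to keep the concentration point inside $\Omega$; near a rough boundary, the norm on $\Omega$ does not seem to give the local bounds \eqref{z}. We also do not know whether Theorem \ref{T3} holds with $L^p(\Omega)$ in place of $L^p(\R^n)$.

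It would also be interesting to know which sets with $|\Omega|=\infty$ and $\lambda_1>0$ carry extremals, and whether the Lorentz space inequalities of \cite{mar} are attained.

\appendix
\section{Appendix}

\subsection{Known results}

Recall that $sp=n$.

\begin{itemize}
\item[(A)] (Adams \cite[Theorem 2]{ada}.) If $\|g\|_p\le1$ and $g$ vanishes outside an open set $E$ of finite measure, then $\int_E\exp((|k|*|g|)^q)\le C|E|$.

\item[(B)] (Strichartz \cite{str2}.) For a bounded open set $A$ there are $c,C>0$ such that
\begin{equation}\label{tru}
\int_Ae^{c|\phi|^q}\le C\quad\text{whenever }\|\phi\|_{H^{s,p}(A)}\le1.
\end{equation}

\item[(C)] (\cite[Corollary 3.3.4 and Theorem 2.2.7]{AH}.) Let $E$ be compact, and suppose that $\|\phi\|_{H^{s,p}}\ge1$ for every Schwartz function $\phi$ equal to $1$ near $E$. Then $E$ carries a probability measure $\nu$ with $\|\mathcal G_s*\nu\|_q\le C(n,p)$. Here $\mathcal G_s$ is the Bessel kernel, which satisfies $|k|\le C\mathcal G_s$ on bounded sets.

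\item[(D)] (Strichartz \cite{str1}.) For the standard tiling of $\R^n$ by unit cubes $Q$,
$$\sum_Q\|u\|_{H^{s,p}(Q)}^p\le C\|u\|_{H^{s,p}(\R^n)}^p.$$

\item[(E)] (The Kato-Ponce inequality, see \cite{GO}.) If $\frac1r=\frac1{r_1}+\frac1{r_2}$ with $r,r_1\in(1,\infty)$ and $r_2\in(1,\infty]$, then
$$\|\phi\psi\|_{H^{s,r}}\le C\|\phi\|_\infty\|\psi\|_{H^{s,r}}+C\|\phi\|_{H^{s,r_1}}\|\psi\|_{r_2}.$$
\end{itemize}

We also need three elementary inequalities. Set $\Psi_a(\xi):=(|a|^{q-1}+|\xi|)^{p-2}|\xi|^2$. Then $\Psi_a(\xi+\xi')\le C(\Psi_a(\xi)+\Psi_a(\xi'))$, and Taylor's formula gives
\begin{equation}\label{Y0}
c\,\Psi_a(h-|a|^{q-2}a)\le\Y(h,a)\le C\,\Psi_a(h-|a|^{q-2}a),
\end{equation}
with constants depending only on $p$. Consequently, for every $\ve>0$,
\begin{gather}
|k||h-\kappa|+|h-\kappa|^p\le\ve|k|^q+C_\ve\Y(h,k),\label{Y1}\\
\Y(h+\xi,a)\le(1+\ve)\Y(h,a)+C_\ve\Psi_a(\xi).\label{Y2}
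\end{gather}
For \eqref{Y2}, use the convexity inequality $\Y(h+\xi,a)\le(1-t)\Y(h,a)+t\Y(h+\xi/t,a)$ with $t$ small, and then \eqref{Y0}.

\subsection{Estimates on annuli}

\begin{lemma}\label{dyadic}
Let $r\in\{p,2p\}$ and $j,l\in\mathbb Z$.
\begin{itemize}
\item[(a)] $\sup_{A_j^*}|\phi|\le C\|\phi\|_{j,2p}$ and $\|\phi\psi\|_{j,r}\le C\|\phi\|_{j,2p}\|\psi\|_{j,r}$. The same holds for the norms on $\R^n$.
\item[(b)] If $g$ is supported in $B_0$, then
\begin{gather*}
\|Ig-m_j(g)\|_{j,r}\le C\sum_le^{-\delta|l-j|}|g|_{l,r},\\
\|Ig(e^{-j/n}\cdot)-m_j(g)\|_{H^{s,p}(B_0)}\le C\|g\|_{L^p(B_j)}+C\sup_l|g|_{l,p}.
\end{gather*}
\item[(c)] $|D(\eta_l\phi)|_{j,p}\le Ce^{-\delta|l-j|}\|\phi\|_{l,p}$.
\item[(d)] If $B_0\subset W$, $v\in L^1(\R^n)$ and $J\ge3$, then
$$\|D((1-\chi_J)v)\|_{L^p(W)}\le\|Dv\|_{L^p(W\setminus B_{J+1})}+C\|v\|_1+C\sum_{l\ge2}e^{-\delta|l-J|}\|v\|_{l,p}.$$
\end{itemize}
\end{lemma}

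\begin{proof}
(a) This follows from (E) and the embeddings $H^{s,2p}\subset L^\infty$ and $H^{s,p}\subset L^{2p}$.

(b) After rescaling to $j=0$ we must estimate $\int(k(y-x)-k(y)\one_{B_0^c}(y))\cdot g(y)\,dy$ for $x\in A_0^*$. Convolution with $k$ maps compactly supported $L^r$ functions into $H^{s,r}_{\rm loc}$, by Mikhlin's theorem. This handles the annuli $A_l$ with $|l|\le3$. For $l>3$, the kernel and its $x$-derivatives are bounded, and $\|g\|_{L^1(A_l)}\le e^{-l/q}|g|_{l,1}$. For $l<-3$ they are $O(e^{l/n}|k(y)|)$, and $\int_{A_l}|k||g|=|g|_{l,1}$. The second estimate is proved in the same way, treating $B_{-3}$ as a single piece.

(c) Rescale to $l=0$. For $|j|\le3$ use the continuity of $D:H^{s,p}\to L^p$. Otherwise use that the kernel of $D$ is $O(|x|^{-n-s})$ away from the origin.

(d) In $W\setminus\bar B_{J+1}$ write $(1-\chi_J)v=v-\sum_{l\ge J}\eta_lv$. In $B_J$ write it as $(1-\chi_2)v+\sum_{2\le l<J}\eta_lv$, and note that $|D((1-\chi_2)v)|\le C\|v\|_1$ in $B_3$. Then apply (c).
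\end{proof}

\end{document}
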